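\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newcommand{\DP}{\mathrm{DP}}

\title{On double-critical graphs of chromatic number ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected graph is double-critical if deleting the two ends of any edge
lowers its chromatic number by two. Erd\H{o}s and Lov\'asz conjectured in
1966 that only complete graphs have this property, and this is known for
chromatic number $k\le 5$. We construct explicitly infinitely many
double-critical $k$-chromatic graphs for every fixed $k\ge 10$. This leaves
only the four cases $k=6,7,8,9$ of the conjecture undecided. The
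construction turns every large minimally unsatisfiable formula into a
double-critical $10$-chromatic graph. As an application, we show that for
every fixed $k\ge 10$ the recognition of double-critical $k$-chromatic
graphs is $\DP$-complete.
\end{abstract}

\section{Introduction}\label{sec:intro}

A connected graph $G$ is \emph{double-critical} if
$\chi(G\setminus\{u,v\})=\chi(G)-2$ for every edge $uv$. Graphs in this
paper are finite and simple, colorings are proper, and a $k$-coloring uses
at most $k$ colors. The following statement, posed at the Tihany colloquium
of 1966, is called the Double-Critical Graph Conjecture.

\begin{conj}[Erd\H{o}s and Lov\'asz, 1968,~\cite{e68}]\label{conj:dc}
The only double-critical $k$-chromatic graph is $K_k$.
\end{conj}

It is the case $s=2$ of the Erd\H{o}s--Lov\'asz Tihany Conjecture, which
asserts that for $s,t\ge 2$ every graph with $\omega(G)<\chi(G)=s+t-1$ has
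two disjoint subgraphs of chromatic numbers at least $s$ and $t$
(see the survey~\cite{survey}). Conjecture~\ref{conj:dc} is easy for
$k\le 4$, and one more case is known.

\begin{thm}[Mozhan~\cite{mozhan} and Stiebitz~\cite{stiebitz}, 1987]
\label{th:five}
Conjecture~\ref{conj:dc} holds for $k\le 5$.
\end{thm}

For larger $k$ it has been proved for line graphs~\cite{ks}, for quasi-line
graphs and graphs of independence number two~\cite{bkps}, and recently for
even-hole-free graphs~\cite{song26}. Kawarabayashi, Pedersen and
Toft~\cite{kpt} proposed the weaker conjecture that a double-critical
$k$-chromatic graph has a $K_k$-minor, and proved it for $k\le 7$. In such a
graph every edge lies in at least $k-2$ triangles. Albar and
Gon\c{c}alves~\cite{ag} combined this with their results on triangles in
$K_r$-minor free graphs to settle the case $k=8$, and Rolek and Song went
one step further.

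\begin{thm}[Rolek and Song, 2018,~\cite{rs}]\label{th:minor}
For $k\le 9$, every double-critical $k$-chromatic graph has a $K_k$-minor.
\end{thm}

We show that Conjecture~\ref{conj:dc} fails for every $k$ beyond the range
of Theorem~\ref{th:minor}, and that for these $k$ the order of a
double-critical graph is not bounded in terms of $k$.

\begin{thm}\label{th:main}
For every $k\ge 10$, there are infinitely many double-critical
$k$-chromatic graphs.
\end{thm}

\begin{cor}\label{cor:tihany}
The Tihany Conjecture is false for $s=2$ and every $t\ge 9$.
\end{cor}

One might hope to repair Conjecture~\ref{conj:dc} by describing the
exceptions. The next theorem rules out any efficient description, under the
usual assumptions of complexity theory. Recall that $\DP$ is the class of
the intersections of a language in NP with a language in coNP. A $\DP$-complete
problem is both NP-hard and coNP-hard.

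\begin{thm}\label{th:dp}
For every fixed $k\ge 10$, deciding whether a graph is double-critical and
$k$-chromatic is $\DP$-complete.
\end{thm}

Both theorems come from a single construction. By a \emph{formula} we mean a
conjunction of clauses, each of which is a disjunction of one, two or three
literals on distinct variables. A formula is \emph{minimally unsatisfiable}
if it is unsatisfiable but becomes satisfiable when any one clause is
removed. Equivalently, it is unsatisfiable and each of its clauses is the
only false clause under some assignment. Let $N_0=4\cdot 12^{34}$.

\begin{thm}\label{th:formula}
From a formula $\varphi$ with at least $N_0$ clauses one can construct in
polynomial time a connected graph $G_\varphi$, with more vertices than
$\varphi$ has clauses, such that $G_\varphi$ is double-critical and
$10$-chromatic if and only if $\varphi$ is minimally unsatisfiable.
\end{thm}

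Here is the idea. We encode a formula with $N$ clauses by a $4$-colorable
graph with $O(N)$ edges, whose $5$-colorings determine truth assignments. We
take two copies of this graph. For each pair of clauses, one from each copy,
we add a small \emph{block}, which needs ten colors when both clauses are
false and only eight otherwise. Deleting the ends of a suitable edge of a
block saves two colors. There are $N^2$ blocks and only $O(N)$ other edges,
so the blocks can be positioned to absorb all the other edges.

Two ingredients are borrowed. The encoding of a formula by powers of a
complete graph is the ``long code'' reduction used for approximate graph
coloring; its analysis goes back to Greenwell and Lov\'asz~\cite{gl} and, in
the presence of spare colors, to Brakensiek and Guruswami~\cite{bg} (see
also~\cite{bbko}). Minimally unsatisfiable formulas were used to build
critical structures by Papadimitriou and Wolfe~\cite{pw} and by Cai and
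Meyer~\cite{cm}. What is new is the block, and the fact that a block can be
placed on any prescribed edge of the encoding.

Section~\ref{sec:powers} describes the $5$-colorings of the powers of $K_4$.
Section~\ref{sec:formula} contains the construction and the proof of
Theorem~\ref{th:formula}. We deduce Theorem~\ref{th:main} and
Corollary~\ref{cor:tihany} in Section~\ref{sec:main}, and
Theorem~\ref{th:dp} in Section~\ref{sec:dp}. No computer is used.

\section{The $5$-colorings of the powers of $K_4$}\label{sec:powers}

Let $[4]=\{1,2,3,4\}$. For a finite non-empty set $S$, the graph $K_4^S$ has
as vertices the maps $x:S\to[4]$, and $x$ is adjacent to $y$ when
$x(\xi)\ne y(\xi)$ for all $\xi\in S$. For each $\xi\in S$ the map
$x\mapsto x(\xi)$ is a $4$-coloring. Its four color classes are the
\emph{$\xi$-layers}. We say that a coloring of $K_4^S$ \emph{points to}
$\xi$ if at most one of its colors appears in two or more $\xi$-layers.

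The following lemma is essentially a special case of a result
of~\cite{bg}. We prove it in order to keep the paper self-contained.

\begin{lem}\label{lem:points}
Every $5$-coloring of $K_4^S$ points to some $\xi\in S$. If $|S|=2$, this
$\xi$ is unique.
\end{lem}

\begin{proof}
Let $c$ be a coloring with colors from a fixed set of five. If $|S|=2$, the
graph is a $4\times 4$ grid in which every independent set lies in a row or
in a column. If $c$ pointed to both elements of $S$, then three of the five
colors would each be confined to one row and to one column. At most
$3+4+4<16$ vertices would then be colored. This proves uniqueness.

Existence is clear for $|S|=1$, so let $|S|\ge 2$. A \emph{$\xi$-line} is a
set of four vertices that agree outside $\xi$. It is \emph{rainbow} if it
has four distinct colors. Given $\xi$, the $\xi$-lines are indexed by the
vertices $h$ of $H=K_4^{S\setminus\{\xi\}}$. Let $c_h(a)$ be the color of
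the vertex of the line $h$ whose $\xi$-coordinate is $a$. We call $a$ its
\emph{position}, and we say that $h$ is rainbow if its line is. For
adjacent vertices $h,h'$ of $H$ we have:
\begin{itemize}
\item[(A)] If $c_h(a)=c_{h'}(b)$ then $a=b$. In particular, a color repeated
  on $h$ does not appear on $h'$.
\item[(B)] If $h$ is rainbow and misses the color $t$, then
  $c_{h'}(a)\in\{c_h(a),t\}$ for every $a$. In particular, $h'$ is rainbow
  unless it repeats $t$.
\end{itemize}

\begin{claim}\label{cl:rainbow}
For some $\xi\in S$, there is a rainbow $\xi$-line.
\end{claim}

We use induction on $|S|$, the case $|S|=1$ being obvious. Take any $\xi$
and suppose that no $\xi$-line is rainbow. For $h\in V(H)$ let $c'(h)$ be a
color repeated on $h$. By (A), $c'$ is a coloring of $H$. Moreover
$c(x)\ne c'(h)$ whenever the restriction of $x$ to $S\setminus\{\xi\}$ is
adjacent to $h$.

By induction, $c'$ has a rainbow $\eta$-line $L$ for some $\eta\ne\xi$. Let
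$\ell(a)$ be its color in position $a$, and let $t$ be the color it misses.
Choose two $\eta$-lines of $K_4^S$ that differ from each other in every
coordinate except $\eta$, and that differ from $L$ in every coordinate
except $\xi$ and $\eta$. On both lines the vertex in position $a$ has color
$\ell(a)$ or $t$. By (A) they do not both repeat $t$, so one of them is
rainbow. This proves the claim. From now on, fix $\xi$ as in
Claim~\ref{cl:rainbow}.

\begin{claim}\label{cl:edge}
Every edge of $H$ has a rainbow end.
\end{claim}

Suppose that a $4$-clique of $H$ has a rainbow vertex, missing the color
$t$. By (A) at most one of the other three vertices repeats $t$, so by (B)
at least three vertices of the clique are rainbow. Hence every $4$-clique
sharing an edge with it also has a rainbow vertex.

An ordered $4$-clique of $H$ is given by one permutation of $[4]$ for each
coordinate. Transposing two entries of one of these permutations changes
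only two vertices of the clique. Thus any two $4$-cliques are linked by a
sequence of $4$-cliques in which consecutive ones share an edge. As every
vertex and every edge of $H$ lies in a $4$-clique, the claim follows.

\medskip
We now show that $c$ points to $\xi$. Note that any three vertices of $H$
have a common neighbor. Also, each common neighbor of two vertices is
adjacent to another common neighbor of these two vertices. So by
Claim~\ref{cl:edge}, any two vertices have a rainbow common neighbor.

Suppose for contradiction that two colors $v\ne w$ each appear in two
$\xi$-layers. Choose $h,h'$ (possibly equal) having the color $v$ in
different positions, and let $N_v$ be the set of their common neighbors. By
(A), the lines of $N_v$ miss $v$. Each of them is adjacent to another line
of $N_v$. One of the two is rainbow, and then by (B) they are colored
identically. So all lines of $N_v$ are rainbow. Moreover, every vertex of
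$H$ has a neighbor in $N_v$. Define $N_w$ in the same way.

All lines of $N_w$ have $v$ in the same position. Indeed, suppose that
$e,e'\in N_w$ have $v$ in different positions. A rainbow common neighbor of
$e$ and $e'$ misses $v$ by (A), so it has $w$ in some position $b$. Since
$e$ and $e'$ miss $w$, both have $v$ in position $b$ by (B), a
contradiction. Similarly, all lines of $N_v$ have $w$ in the same position
$p$. Applying (B) to an edge between $N_v$ and $N_w$ shows that $p$ is also
the position of $v$ on the lines of $N_w$.

As $v$ and $w$ each appear in two layers, there are $h_1,h_2\in V(H)$ and
$a,b\ne p$ with $c_{h_1}(a)=v$ and $c_{h_2}(b)=w$. Let $g$ be a rainbow
common neighbor of $h_1$ and $h_2$. It contains $v$ or $w$, say $v$. By (A)
applied to $h_1$, the position of $v$ on $g$ is $a$. By (A) applied to a
neighbor of $g$ in $N_w$, this position is $p$. This contradiction concludes
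the proof of the lemma.
\end{proof}

\section{Proof of Theorem~\ref{th:formula} : from formulas to graphs}
\label{sec:formula}

Call a $4$-coloring \emph{complete} if each of the six pairs of colors
appears on the ends of some edge. A vertex is \emph{alone} in a coloring if
no other vertex has its color.

Recall that the Heawood graph is cubic and bipartite, and has $14$ vertices
and girth $6$. Let $B$ be obtained from two copies of it by gluing them
along an edge $r_1r_2$, called the \emph{root edge} of $B$. Then $B$ is
connected and bipartite, and it has $26$ vertices, minimum degree $3$ and no
$4$-cycle. Let $T=V(B)\cup\{r_1r_2\}$, so that $|T|=27$.

\begin{lem}\label{lem:B}
For every $\tau\in T$ there is a complete $4$-coloring $\beta_\tau$ of $B$
such that
\begin{itemize}
\item if $\tau$ is a vertex, then $\tau$ is alone in $\beta_\tau$, and
\item if $\tau=r_1r_2$, then both $r_1$ and $r_2$ are alone in $\beta_\tau$.
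\end{itemize}
\end{lem}

\begin{proof}
Let $\tau$ be a vertex, and let $n_1,n_2,n_3$ be three of its neighbors.
Color $\tau$ with $4$. On the side of the bipartition opposite to $\tau$,
color $n_2$ with $2$, $n_3$ with $3$, and all other vertices with $1$. On
the side of $\tau$, color the other neighbors of $n_2$ with $3$ and all
remaining vertices with $2$. This is a coloring because $\tau$ is the only
common neighbor of $n_2$ and $n_3$. The three pairs containing $4$ appear at
$\tau$. The pairs $\{2,3\}$ and $\{1,3\}$ appear at any other neighbor of
$n_2$, and the pair $\{1,2\}$ appears at any other neighbor of $n_3$.

Now let $\tau=r_1r_2$. Color $r_1$ with $3$ and $r_2$ with $4$. In the first
Heawood graph, color the remaining vertices with $1$ on the side of $r_1$
and with $2$ on the side of $r_2$. In the second one, do the opposite. Both
$r_1$ and $r_2$ have neighbors of colors $1$ and $2$, so the coloring is
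complete.
\end{proof}

Let $\varphi$ be a formula with $N\ge N_0$ clauses $C_i$, indexed by
$i\in\mathbb Z_N$. We define a set $S_i$ of \emph{states} of $C_i$, of two
kinds.
\begin{itemize}
\item A \emph{passive} state is an assignment of the variables of $C_i$ that
  satisfies $C_i$.
\item An \emph{active} state is a pair $(\alpha_i,\tau)$, where $\tau\in T$
  and $\alpha_i$ is the unique assignment of these variables that falsifies
  $C_i$.
\end{itemize}
Each state $\xi$ gives a value $\xi(z)\in\{0,1\}$ to each variable $z$ of
$C_i$. Let $X_i=K_4^{S_i}$. Since $|S_i|\le 7+27=34$, the graph $X_i$ has at
most $M=12^{34}/2$ edges, and $N\ge 8M$.

The next lemma is the key point of the construction. It holds for every
edge of $X_i$, whatever colors its ends take in the different states.

\begin{lem}\label{lem:module}
Every edge $e$ of $X_i$ is the root edge of a copy of $B$ in $X_i$ with the
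following property. For each $\xi\in S_i$, the coloring $x\mapsto x(\xi)$ of
this copy is, up to the names of the colors,
\begin{itemize}
\item the $2$-coloring of $B$, if $\xi$ is passive, and
\item the coloring $\beta_\tau$, if $\xi=(\alpha_i,\tau)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $e=x_1x_2$. For each state $\xi$ take the coloring of $B$ required in
the statement. Since $x_1(\xi)\ne x_2(\xi)$, we can rename its colors within
$[4]$ so that $r_1$ gets $x_1(\xi)$ and $r_2$ gets $x_2(\xi)$. Call the
result $\gamma_\xi$. Send each $b\in V(B)$ to the vertex
$\xi\mapsto\gamma_\xi(b)$ of $X_i$. This map preserves edges, and it sends
$r_1r_2$ to $e$. It is injective because every vertex of $B$ is alone in
some $\gamma_\xi$.
\end{proof}

We call such a copy of $B$ a \emph{module} of $C_i$, \emph{rooted} at $e$.
It need not be an induced subgraph.

We now glue the graphs $X_i$ together. The four constant maps form a clique
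of $X_i$, whose vertices we call the \emph{constants}. For each variable $z$
of $C_i$, the maps $\xi\mapsto y(\xi(z))$, with $y:\{0,1\}\to[4]$, induce in
$X_i$ a copy $Y_z$ of $K_4^{\{0,1\}}$. Every assignment of the variables of
$C_i$ occurs in some state, so the copies attached to different variables of
$C_i$ share only the constants. Let $A$ be obtained from the disjoint union
of the graphs $X_i$ by identifying, in the natural way, the constants of all
the $X_i$ and, for each variable $z$, all the copies of $Y_z$. Each $X_i$ is
a subgraph of $A$, and every edge of $A$ lies in some $X_i$.

\begin{lem}\label{lem:upper}
For every assignment $\alpha$ of the variables of $\varphi$ and every
$\tau\in T$, there is a $4$-coloring of $A$ in which
\begin{itemize}
\item every module of a clause satisfied by $\alpha$ has only two colors, and
\item every module of a clause falsified by $\alpha$ is colored by
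  $\beta_\tau$, up to the names of the colors.
\end{itemize}
\end{lem}

\begin{proof}
If $\alpha$ satisfies $C_i$, let $\xi_i$ be the restriction of $\alpha$ to
the variables of $C_i$. Otherwise let $\xi_i=(\alpha_i,\tau)$. Give each
vertex $x$ of $X_i$ the color $x(\xi_i)$. These colorings agree on
identified vertices, since $\xi_i(z)=\alpha(z)$ for each variable $z$ of
$C_i$. The conclusion follows from Lemma~\ref{lem:module}.
\end{proof}

\begin{lem}\label{lem:lower}
For every $5$-coloring of $A$, there is an assignment $\alpha$ such that
every module of every clause falsified by $\alpha$ has at least four colors.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:points}, the coloring of $X_i$ points to some state
$\xi_i$, and the coloring of $Y_z$ points to a unique value
$\alpha(z)\in\{0,1\}$. If $z$ is a variable of $C_i$, the $\xi_i$-layers of
$X_i$ meet $Y_z$ in its $\xi_i(z)$-layers. So the coloring of $Y_z$ points
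to $\xi_i(z)$, and therefore $\xi_i(z)=\alpha(z)$.

Suppose that $\alpha$ falsifies $C_i$. Then $\xi_i$ is active, so the
$\xi_i$-layers split any module of $C_i$ into the four classes of a complete
coloring. Let $t$ be a color such that each other color appears in at most
one $\xi_i$-layer. Any two of the four classes are joined by an edge, so at
most one class is entirely colored $t$. Choose a vertex in each class, with
a color different from $t$ whenever this is possible. These four vertices
have distinct colors.
\end{proof}

Let $A'$ be a disjoint copy of $A$, and let $X'_j$ be its subgraph
corresponding to $X_j$. For each pair $(i,j)\in\mathbb Z_N^2$ we choose a
module $B_{ij}$ in $X_i$ and a module $B'_{ij}$ in $X'_j$, subject to two
conditions.
\begin{itemize}
\item[(R)] For each $i$, each edge $e$ of $X_i$ and each constant $c$ of
  $A'$, there is a $j$ such that $B_{ij}$ is rooted at $e$ and $B'_{ij}$
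  contains $c$.
\item[(C)] For each $j$, each edge $e$ of $X'_j$ and each constant $c$ of
  $A$, there is an $i$ such that $B'_{ij}$ is rooted at $e$ and $B_{ij}$
  contains $c$.
\end{itemize}
Such a choice exists. For a fixed $i$, condition (R) makes at most $4M$
requests. By Lemma~\ref{lem:module}, any single pair $(i,j)$ can meet one
request: root $B_{ij}$ at $e$, and root $B'_{ij}$ at an edge of $X'_j$
incident to $c$. We use for (R) the pairs with $j-i\in\{0,\dots,4M-1\}$.
Symmetrically, we use for (C) the pairs with $j-i\in\{4M,\dots,8M-1\}$.
These two sets of pairs are disjoint since $N\ge 8M$. The modules of the
unused pairs are arbitrary.

The graph $G=G_\varphi$ is obtained from $A\cup A'$ in three steps.
\begin{enumerate}
\item Join every vertex of $A$ to the four constants of $A'$, and every
  vertex of $A'$ to the four constants of $A$.
\item For each pair $(i,j)$, join every vertex of $B_{ij}$ to every vertex
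  of $B'_{ij}$.
\item For each pair $(i,j)$, add two adjacent new vertices, called the
  \emph{hubs} of $(i,j)$, and join both of them to every vertex of $B_{ij}$
  and of $B'_{ij}$.
\end{enumerate}
The modules $B_{ij}$ and $B'_{ij}$ together with the two hubs form the
\emph{block} $(i,j)$. The graph $G$ is connected and has more than $2N^2$
vertices. It can be constructed in polynomial time, as the graphs $X_i$ have
bounded size.

\begin{lem}\label{lem:edges}
For every edge $uv$ of $G$, there is a pair $(i,j)$ such that one of the
following holds:
\begin{itemize}
\item[(a)] $u$ and $v$ are the hubs of $(i,j)$;
\item[(b)] one of $u,v$ is a hub of $(i,j)$ and the other lies in $B_{ij}$
  or $B'_{ij}$;
\item[(c)] one of $u,v$ lies in $B_{ij}$ and the other lies in $B'_{ij}$;
\item[(d)] $uv$ is the root edge of $B_{ij}$ or of $B'_{ij}$.
\end{itemize}
\end{lem}

\begin{proof}
The edges added in Step~3 satisfy (a) or (b), and those added in Step~2
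satisfy (c). The edges of $A$ and of $A'$ satisfy (d), by (R) and (C).
Finally, consider an edge of Step~1, say between a vertex $u$ of $A$ and a
constant $v$ of $A'$. The vertex $u$ is an end of an edge $e$ of some $X_i$.
Applying (R) to $e$ and $v$ gives (c).
\end{proof}

\begin{lem}\label{lem:ten}
Let $I\subseteq\mathbb Z_N$ be such that the clauses $C_i$ with $i\in I$
cannot all be satisfied. Then the subgraph of $G$ induced by $A$, $A'$ and
the hubs of the pairs in $I\times I$ is not $9$-colorable.
\end{lem}

\begin{proof}
Suppose that it has a $9$-coloring. The constants of $A'$ have four distinct
colors, which by Step~1 do not appear on $A$. So $A$ has at most five
colors. By Lemma~\ref{lem:lower}, there is an $i\in I$ such that every
module in $X_i$ has at least four colors. Symmetrically, there is a $j\in I$
such that every module in $X'_j$ has at least four colors. In the block
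$(i,j)$, the two modules and the pair of hubs are pairwise completely
joined. Hence this block has at least $4+4+2=10$ colors, a contradiction.
\end{proof}

\begin{lem}\label{lem:eight}
If $\varphi$ is minimally unsatisfiable, then $G\setminus\{u,v\}$ is
$8$-colorable for every edge $uv$ of $G$.
\end{lem}

\begin{proof}
Let $(i,j)$ be given by Lemma~\ref{lem:edges}. Choose $\tau\in T$ so that
every vertex of $\{u,v\}$ lying in $B_{ij}$ is alone in $\beta_\tau$. This
is possible by Lemma~\ref{lem:B}, because these vertices are either at most
one vertex or the two ends of the root edge. Choose $\tau'$ in the same way
for $B'_{ij}$.

Let $\alpha$ be an assignment that falsifies only $C_i$, and let $\alpha'$
be one that falsifies only $C_j$. Using Lemma~\ref{lem:upper}, color $A$
according to $(\alpha,\tau)$ with the colors $1,2,3,4$, and color $A'$
according to $(\alpha',\tau')$ with the colors $5,6,7,8$. All edges between
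$A$ and $A'$ are then properly colored. Now delete $u$ and $v$. It remains
to color the hubs, and this can be done separately in each block.

In a block other than $(i,j)$, at least one of the two modules belongs to a
satisfied clause. The two modules then use at most $2+4$ colors, which
leaves two colors for the hubs.

In the block $(i,j)$, each of $u$ and $v$ was either a hub, or the only
vertex of its color in the two modules. So the number of hubs that remain
equals the number of colors that the deletion has removed from the modules.
We give these colors to the remaining hubs.
\end{proof}

We can now finish the proof. Suppose that $\varphi$ is minimally
unsatisfiable. By Lemma~\ref{lem:ten} we have $\chi(G)\ge 10$, and by
Lemma~\ref{lem:eight} we have $\chi(G\setminus\{u,v\})\le 8$ for every edge
$uv$. Deleting two vertices lowers the chromatic number by at most two, so
both inequalities are equalities. Thus $G$ is double-critical and
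$10$-chromatic.

Suppose next that $\varphi$ is satisfiable. Apply Lemma~\ref{lem:upper} to
$A$ and to $A'$ with a satisfying assignment and with disjoint sets of four
colors. Every module has two colors, so the coloring extends to the hubs and
$\chi(G)\le 8$.

Finally, suppose that $\varphi$ remains unsatisfiable without some clause
$C_i$. Apply Lemma~\ref{lem:ten} with $I=\mathbb Z_N\setminus\{i\}$. It
shows that deleting the two hubs of $(i,i)$ leaves a graph of chromatic
number at least $10$. So $G$ is not a double-critical $10$-chromatic graph.
This concludes the proof of Theorem~\ref{th:formula}.

\section{Proof of Theorem~\ref{th:main} : the case of $k\ge 10$ colors}
\label{sec:main}

To increase the chromatic number we add universal vertices. The following
lemma is a special case of a proposition of~\cite{kpt}.

\begin{lem}\label{lem:join}
Let $G$ be a connected graph with at least one edge, and let $G^+$ be
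obtained by adding a vertex adjacent to all vertices of $G$. Then
$\chi(G^+)=\chi(G)+1$, and $G^+$ is double-critical if and only if $G$ is.
\end{lem}

\begin{proof}
Adding a universal vertex raises the chromatic number of any graph by one.
So an edge of $G$ satisfies the required equality in $G^+$ if and only if it
does in $G$. For the edge between the new vertex and a vertex $v$ of $G$, we
need $\chi(G\setminus\{v\})=\chi(G)-1$. If $G$ is double-critical, this
follows from $\chi(G\setminus\{u,v\})=\chi(G)-2$ for a neighbor $u$ of $v$.
\end{proof}

For $N\ge N_0$, consider the formula
\[
\varphi_N \;=\; z_1\wedge(\neg z_1\vee z_2)\wedge\dots\wedge
(\neg z_{N-2}\vee z_{N-1})\wedge\neg z_{N-1},
\]
which has $N$ clauses. It is unsatisfiable. For $1\le i\le N$, the
assignment that makes exactly $z_1,\dots,z_{i-1}$ true falsifies only the
$i$-th clause. By Theorem~\ref{th:formula}, the graph $G_{\varphi_N}$ is
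double-critical and $10$-chromatic, and it has more than $N$ vertices. By
Lemma~\ref{lem:join}, adding $k-10$ universal vertices gives a
double-critical $k$-chromatic graph. Since $N$ is arbitrarily large, this
proves Theorem~\ref{th:main}.

For Corollary~\ref{cor:tihany}, let $t\ge 9$ and let $G$ be a
double-critical $(t+1)$-chromatic graph with more than $t+1$ vertices. If
$G$ contained $K_{t+1}$, take an edge with an end outside this clique.
Deleting the ends of this edge would leave a $K_t$, which is impossible. So
$\omega(G)<\chi(G)$. On the other hand, any subgraph of chromatic number at
least $2$ contains an edge, so any subgraph disjoint from it is
$(t-1)$-colorable. Thus $G$ is a counterexample for the pair $(2,t)$.

\section{Application to the recognition of double-critical graphs}
\label{sec:dp}

We derive Theorem~\ref{th:dp} from the following result, in which clauses
may have any length. Reductions are polynomial-time many-one reductions.

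\begin{thm}[Papadimitriou and Wolfe, 1988,~\cite{pw}]\label{th:pw}
Deciding whether a conjunction of clauses is minimally unsatisfiable is
$\DP$-complete.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{th:dp}]
Fix $k\ge 10$. A graph $G$ is double-critical and $k$-chromatic exactly when
two conditions hold. The first is that $G$ is connected and
$G\setminus\{u,v\}$ is $(k-2)$-colorable for every edge $uv$. This condition
is in NP. The second is that $G$ is not $(k-1)$-colorable, and it is in
coNP. So the problem is in $\DP$.

For hardness, consider an instance of the problem in Theorem~\ref{th:pw}.
Instances with no clause, with an empty clause, or with two opposite
literals in one clause are easy to decide. We may therefore assume that
there is at least one clause, and that each clause is non-empty and uses
distinct variables.

To \emph{split} a clause $D_1\vee D_2$, where $D_1$ may be empty, replace it
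by the two clauses $D_1\vee z$ and $\neg z\vee D_2$, where $z$ is a new
variable. This does not affect the satisfiability of the instance, nor that
of the instance minus any other clause. Moreover, removing either new clause
gives a satisfiable instance if and only if removing $D_1\vee D_2$ did. So
the new instance is minimally unsatisfiable if and only if the old one is.

By repeatedly splitting with two literals in $D_1$, we make all clauses have
at most three literals. Then, by splitting with one literal in $D_2$, we
raise the number of clauses to at least $N_0$. Let $\varphi$ be the
resulting formula, and add $k-10$ universal vertices to $G_\varphi$. By
Theorem~\ref{th:formula} and Lemma~\ref{lem:join}, the graph obtained is
double-critical and $k$-chromatic if and only if the original instance is
minimally unsatisfiable.
\end{proof}

\section{Conclusion}\label{sec:concl}

Let $k_0$ be the least chromatic number of a non-complete double-critical
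graph. By Lemma~\ref{lem:join}, Conjecture~\ref{conj:dc} is true for $k<k_0$
and false for $k\ge k_0$. Theorems~\ref{th:five} and~\ref{th:main} give
\[ 6\le k_0\le 10 . \]
We were not able to determine $k_0$. Ten is the limit of the present block.
A module contains an edge, so it has two colors when its clause is true. It
must gain two more when its clause is false, and the two modules and the
hubs of a block use disjoint sets of colors. Going lower seems to require
blocks in which the two halves of the graph share colors. We expect that
such blocks exist.

\begin{conj}
There is a non-complete double-critical $6$-chromatic graph.
\end{conj}

We made no attempt to keep the graphs small, and $G_\varphi$ has more than
$10^{74}$ vertices. It would be interesting to find a double-critical
non-complete graph that can be checked by computer.

Finally, the graphs $X_i$ have very large minimum degree, so our examples
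have large clique minors and say nothing about the weaker conjecture of
Kawarabayashi, Pedersen and Toft. They also say nothing about the balanced
case $s=t$ of the Tihany Conjecture.

\begin{thebibliography}{99}

\bibitem{ag}
B.~Albar and D.~Gon\c{c}alves.
On triangles in $K_r$-minor free graphs.
\emph{J. Graph Theory}, 88:154--173, 2018. arXiv:1304.5468.

\bibitem{bkps}
J.~Balogh, A.~V. Kostochka, N.~Prince, and M.~Stiebitz.
The Erd\H{o}s--Lov\'asz Tihany conjecture for quasi-line graphs.
\emph{Discrete Math.}, 309:3985--3991, 2009.

\bibitem{bbko}
L.~Barto, J.~Bul\'in, A.~Krokhin, and J.~Opr\v{s}al.
Algebraic approach to promise constraint satisfaction.
\emph{J. ACM}, 68(4), Article 28, 2021.

\bibitem{bg}
J.~Brakensiek and V.~Guruswami.
New hardness results for graph and hypergraph colorings.
In \emph{31st Conference on Computational Complexity}, LIPIcs 50,
Article 14, 2016.

\bibitem{cm}
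J.-Y. Cai and G.~E. Meyer.
Graph minimal uncolorability is $D^P$-complete.
\emph{SIAM J. Comput.}, 16:259--277, 1987.

\bibitem{e68}
P.~Erd\H{o}s.
Problem 2.
In \emph{Theory of Graphs (Proc. Colloq., Tihany, 1966)}, page 361.
Academic Press, 1968.

\bibitem{gl}
D.~Greenwell and L.~Lov\'asz.
Applications of product colouring.
\emph{Acta Math. Acad. Sci. Hungar.}, 25:335--340, 1974.

\bibitem{kpt}
K.~Kawarabayashi, A.~S. Pedersen, and B.~Toft.
Double-critical graphs and complete minors.
\emph{Electron. J. Combin.}, 17:R87, 2010. arXiv:0810.3133.

\bibitem{ks}
A.~V. Kostochka and M.~Stiebitz.
Partitions and edge colourings of multigraphs.
\emph{Electron. J. Combin.}, 15:N25, 2008.

\bibitem{mozhan}
N.~N. Mozhan.
Twice critical graphs with chromatic number five.
\emph{Metody Diskret. Analiz.}, 46:50--59, 1987.

\bibitem{pw}
C.~H. Papadimitriou and D.~Wolfe.
The complexity of facets resolved.
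\emph{J. Comput. System Sci.}, 37:2--13, 1988.

\bibitem{rs}
M.~Rolek and Z.-X. Song.
Clique minors in double-critical graphs.
\emph{J. Graph Theory}, 88:347--355, 2018. arXiv:1603.06964.

\bibitem{survey}
Z.-X. Song.
A survey on the Erd\H{o}s--Lov\'asz Tihany Conjecture.
\emph{Adv. Math. (China)}, 51:259--274, 2022.

\bibitem{song26}
Z.-X. Song.
The Erd\H{o}s--Lov\'asz Tihany Conjecture holds for all even-hole-free
graphs. arXiv:2607.20376, 2026.

\bibitem{stiebitz}
M.~Stiebitz.
$K_5$ is the only double-critical $5$-chromatic graph.
\emph{Discrete Math.}, 64:91--93, 1987.

\end{thebibliography}
\end{document}
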